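\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{subsection}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\Bun}{\on{Bun}}\nc{\QCoh}{\on{QCoh}}\nc{\Hom}{\on{Hom}}
\nc{\Sym}{\on{Sym}}\nc{\Cl}{\on{Cliff}}\nc{\LS}{\on{LocSys}}
\nc{\Sp}{\on{Sp}}\nc{\SO}{\on{SO}}\nc{\RG}{\on{R\Gamma}}
\nc{\Poinc}{\on{Poinc}}\nc{\IC}{\on{IC}}\nc{\St}{\on{St}}
\nc{\BA}{\mathbb A}\nc{\BC}{\mathbb C}\nc{\BL}{\mathbb L}\nc{\BP}{\mathbb P}
\nc{\CC}{\mathcal C}\nc{\CD}{\mathcal D}\nc{\CE}{\mathcal E}\nc{\CF}{\mathcal F}
\nc{\CG}{\mathcal G}\nc{\CH}{\mathcal H}\nc{\CK}{\mathcal K}\nc{\CL}{\mathcal L}
\nc{\CM}{\mathcal M}\nc{\CN}{\mathcal N}\nc{\CO}{\mathcal O}\nc{\CP}{\mathcal P}
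\nc{\CS}{\mathcal S}\nc{\CU}{\mathcal U}\nc{\CV}{\mathcal V}
\nc{\sH}{\mathsf H}\nc{\sW}{\mathsf W}\nc{\sT}{\mathsf T}\nc{\cusp}{\mathsf c}
\nc{\fW}{\mathfrak W}\nc{\fB}{\mathfrak B}\nc{\bA}{\mathbf A}
\nc{\one}{\mathbf 1}\nc{\eps}{\varepsilon}\nc{\la}{\langle}\nc{\ra}{\rangle}
\nc{\iso}{\xrightarrow{\ \sim\ }}

\begin{document}

\title{Global relative Langlands duality for $\mathfrak{osp}(2n+1|2n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the global conjecture of Braverman, Finkelberg, Kazhdan and Travkin over the locus of irreducible local systems, for all $n$ and all curves of genus at least $2$. Namely, we construct a geometric Langlands equivalence for the cuspidal $D$-modules on the stack of metaplectic bundles, and show that it turns the theta-lifting from $\SO(2n+1)$ into the tensor product with a spinor bundle. In particular, the theta-lifting followed by its adjoint is the tensor product with the Clifford algebra of $H^1_{\on{dR}}(C,\CE)$. This is a categorical Rallis inner product formula.
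\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Theta-lifting and central $L$-values}
The theta correspondence relates automorphic forms on $\SO(2n+1)$ to automorphic forms on the metaplectic cover of $\Sp(2n)$. Both groups have the dual group $\Sp(2n)$. The formulas of Waldspurger and Rallis express the norm of the lift of a cusp form through the central value of its standard $L$-function.

The relative Langlands program \cite{bzsv} predicts categorical versions of such formulas. Let $C$ be a smooth connected projective curve over $\BC$, of genus $g\geq2$. If $E$ is a symplectic local system on $C$ without horizontal sections, then $H^1_{\on{dR}}(C,E)$ carries a nondegenerate symmetric form. Its Clifford algebra plays the role of $L(E,1/2)$, and the spinor module $S_E$ plays the role of a square root of this value.

\subsection{The subject of \cite{bfkt}}
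Braverman, Finkelberg, Kazhdan and Travkin computed the local unramified Weil category of this dual pair. They also proposed a global statement \cite[Conjecture 1.5.1]{bfkt}, which for $n=1$ goes back to Lysenko \cite[Conjecture 1.2.4]{ly2}. It presupposes a Langlands equivalence for metaplectic bundles, itself conjectural. It asserts that this equivalence sends the theta kernel to a sheaf on the diagonal of $\LS_{\Sp(2n)}\times\LS_{\Sp(2n)}$ with fibers $S_E$. A conditional consequence \cite[Corollary 1.5.2]{bfkt} is that lifting an eigensheaf and lifting it back multiplies it by the Clifford algebra.

\subsection{The subject of this paper}
Let $Y$ be the stack of irreducible $\Sp(2n)$-local systems, that is, those with no reduction to a proper parabolic subgroup. Over $Y$ we prove all of the above, including the existence of the equivalence. Thus we construct a Hecke-equivariant equivalence
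\[
\BL^-\colon D_{1/2}(\Bun^\omega_{\Sp(2n)})_{\on{cusp}}\iso\QCoh(Y)
\]
and a vector bundle $\CS$ on $Y$ with fibers $S_E$. We show that the theta-lifting $\Psi$ of cuspidal objects becomes $\CS\otimes-$, and that the monad $\Psi^R\Psi$ is the Clifford algebra. The precise statement is Theorem~\ref{main}.

We make no claim about reducible local systems. We also do not prove that the metaplectic eigensheaves are perverse, which is a part of Lysenko's conjecture. In \cite{bfkt} the lifting back is defined by the Verdier dual kernel. We use the right adjoint $\Psi^R$ instead, and show that it is given by the theta kernel itself.

\subsection{Earlier work and the method}
The theta sheaf and the metaplectic Satake equivalence are due to Lysenko \cite{ly1}; our use of the Heisenberg group follows Lafforgue and Lysenko \cite{ll1}. For $n=1$, Lysenko \cite{ly2} computed the tensor square of the Whittaker coefficients of a lifted eigensheaf. For twisted sheaves on general groups, Bogdanova \cite{bo} proved the non-vanishing of cuspidal Whittaker coefficients in adjoint type, and Park \cite{p} studied the spectral action in the Betti setting. The quantum equivalence of \cite{oa} concerns irrational levels, whereas ours is rational.

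The closest result of a similar kind is the recent theorem of Chen and Wang \cite{cw} on the Gross--Prasad period over the neutral component of the irreducible locus. Like them, we combine a Clifford action with a rank computation. Clifford actions on periods were constructed, for polarized Hamiltonian spaces, by Liu and Wang \cite{lw}. In our case there is no polarization, and one of the two categories is not known in advance.

Our main input is the untwisted geometric Langlands theorem \cite{glc}. The proof has three steps.

First, we show that a nonzero cuspidal object has a nonzero lift in equal rank, and none in smaller rank (\S\ref{s:tower}). This is false for classical cusp forms. We use the tower property of Rallis \cite{r}, the two resolutions of a cone from \cite[Lemma 3.1.1]{bfkt}, and an amplitude estimate inspired by Beraldo's proof that cuspidal objects are tempered \cite{be}.

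Second, we compute Whittaker coefficients in both directions (\S\ref{s:whit}). This geometrizes computations of Furusawa \cite{f} and the unfolding of Novodvorsky's integral; see \cite{ll2} for other dual pairs. It shows that $\Psi^R\Psi$ has the rank of the Clifford algebra.

Third, we construct the Clifford generators (\S\ref{s:cliff}). Their anticommutator is supported on the diagonal of $C^2$, and an Euler class computation shows that it is nonzero.

\section{Setup}

\subsection{Conventions}
We write $D(-)$ for the dg-category of $D$-modules. We work with the $!$-pullback, the $!$-tensor product and the renormalized direct image of \cite{dg1}. They satisfy base change and the projection formula, so we use the notation of functions: $\CF(y)$ is a pullback, $\int$ is a direct image, $\one$ is the dualizing sheaf, and $e^f$ is the exponential $D$-module, with $e^0=\one$. The sign $\approx$ means an isomorphism up to a locally constant cohomological shift. An object vanishes if its fibers at all geometric points do. Our constructions commute with extension of the ground field.

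Let $\omega$ be the canonical bundle of $C$. For a vector bundle $\CG$ on $C\times S$, let $\Bun_\CG\to S$ be the stack of $\CG$-torsors. A map $\pi\colon\CG\to\omega$ defines a function $\la\pi,-\ra\colon\Bun_\CG\to H^1(C,\omega)=\BA^1$. We use two forms of Fourier inversion. Both are checked on the complex $H^0(\CG(D))\to\CG(D)/\CG$ for a large divisor $D$.
\begin{itemize}
\item[(O)] If an object on a $\Bun_\CG$-torsor over $S$ is equivariant against $e^{\la\pi,-\ra}$, then its direct image to $S$ is supported on $\{\pi=0\}$. There the object is a pullback from $S$, and the direct image inverts the pullback up to a shift.
\item[(P)] Let $\CG_1\subset\CG$ be a subbundle and $\pi_1\colon\CG_1\to\omega$. The direct image of $e^{\la\pi_1,-\ra}$ to $\Bun_\CG$ is, up to a shift, $\xi\mapsto\int_\pi e^{\la\pi,\xi\ra}$, where $\pi\colon\CG\to\omega$ runs over the extensions of $\pi_1$.
\end{itemize}

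\subsection{Cuspidal categories}
Let $\Bun^+_m$ be the stack of $\SO(2m+1)$-bundles $V$, and put $\CD^+_m=D(\Bun^+_m)$. Let $\Bun^-_n$ be the stack of rank $2n$ bundles $M$ with an $\omega$-valued symplectic form. Let $\CD^-_n$ be the category of $D$-modules on the gerbe of square roots of $\det\RG(M)$ on which $\mu_2$ acts by the sign character. Let $\CC^\pm\subset\CD^\pm$ be the cuspidal subcategories, where all constant terms along proper parabolic subgroups vanish. We fix $n\geq1$ and omit the index when it equals $n$.

A modification $V'$ of $V$ at $x\in C$ is \emph{minimal} if $\lambda=V'/(V\cap V')$ is one-dimensional. Minimal modifications form a quadric $Q$ of dimension $2m-1$. The minimal modifications $M'$ of $M$ form a bundle of affine lines over $\BP(M_x)$. The isomorphism $\det\RG(M')=\det\RG(M)\otimes\lambda^2$ identifies the two gerbes. We define $\sH^\pm\colon\CD^\pm\to\CD^\pm\otimes D(C)$ by
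\[
(\sH^+A)(V,x)=\int_{V'}A(V')[1-2m],\qquad(\sH^-B)(M,x)=\int_{M'}B(M')[-2n].
\]
By the Satake equivalence and its metaplectic version \cite{ly1,gl}, the representations of the dual symplectic group act on $\CD^\pm$ by Hecke functors over the powers of $C$. The tautological representation $\St$ acts by $\sH^\pm$; in the metaplectic case the extension from the minimal orbit is clean. We write $\sH_x$ for the fiber at $x$, and $\sH_\CM=\int_C\CM\otimes\sH$ for a compact $\CM\in D(C)$. The adjoints of $\sH_\CM$ are of the same form.

Let $j\colon\CU\hookrightarrow\Bun^\pm$ be the union of the Harder--Narasimhan strata of type $\leq(2g-2)\rho^\vee$. It is open and quasi-compact.

\begin{lem}\label{basic}
\textup{(a)} Every cuspidal object is the $*$-extension of its restriction to $\CU$.

\textup{(b)} The inclusion $\CC^\pm\subset\CD^\pm$ has a left adjoint $\cusp$.

\textup{(c)} The functor $\sH^\pm$ preserves cuspidality and commutes with $\cusp$.
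\end{lem}

\begin{proof}
(a) This is one half of \cite[Proposition 1.4.6]{dg3}, and the twisting does not affect its proof. The type of any other stratum exceeds $2g-2$ on some simple root. Over this stratum the corresponding map $\Bun_P\to\Bun_L$ is a unipotent gerbe, so the $!$-restriction to the stratum is computed by a constant term.

(b) The constant term functors have left adjoints \cite[Proposition 1.1.2]{dg3}. This rests on the local acyclicity theorem of \cite{bg}, whose twisted version is in \cite{ly3}.

(c) A modification of a $P$-bundle inherits a $P$-structure. Stratify the Hecke stack by the degree of the induced modification of the Levi bundle. Fix the modified $P$-bundle and the original Levi bundle, and integrate the Hecke kernel over the rest. The result comes from the local Hecke stack of $L$, so it is constant along the fibers of $\Bun_P\to\Bun_L$. The remaining integral is then a constant term of the original object. The second claim follows by adjunction.
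\end{proof}

For $B\in\CC^\pm$ and $X\in\CD^\pm$ we put $\la B,X\ra=\int_\CU B\otimes X$. This makes sense since the twisting has order two. The Hecke functors are self-adjoint for this pairing.

Let $f\colon\fW^\pm\to\Bun^\pm$ be the stack of bundles with a maximal isotropic flag whose successive quotients are identified with $\omega^n,\ldots,\omega^2,\omega$. In both cases the next quotient is $\CO$. Let $\chi\colon\fW^\pm\to\BA^1$ be the sum of the $n$ extension classes of $\omega^{i-1}$ by $\omega^i$. Rescaling the summands is immaterial, because of the torus action. The gerbe is trivial on $\fW^-$. We put
\[
\Poinc^\pm=f_*e^\chi,\qquad\sW^\pm(X)=\int_{\fW^\pm}X\otimes e^\chi.
\]

\subsection{The spectral side}
Let $\CE$ be the tautological rank $2n$ local system on $C$, parametrized by $\LS=\LS_{\Sp(2n)}(C)$. We need the following part of the geometric Langlands theorem; see \cite{glc}, especially \S1 of part IV, and part V.

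\begin{thm}\label{GLC}
The category $\QCoh(\LS)$ acts on $\CD^+$, with $\sH^+=\CE\otimes-$. The functor $\cusp$ is the localization to the open substack $Y$. There is a $\QCoh(Y)$-linear equivalence $\BL^+\colon\CC^+\iso\QCoh(Y)$ with $\Gamma(Y,\BL^+A)\approx\sW^+(A)$. The images of $\CO_Y$ under compositions of the functors $\sH_\CM$ generate $\QCoh(Y)$.
\end{thm}

The stack $Y$ is a smooth separated Deligne--Mumford stack, and it is irreducible \cite[\S2.11]{bd}. A point of $Y$ is an orthogonal sum of pairwise non-isomorphic irreducible symplectic local systems. Hence $\RG_{\on{dR}}(C,\CE)=\CH[-1]$ over $Y$, where $\CH$ is an orthogonal vector bundle of rank $2\nu$, with $\nu=n(2g-2)$. Let $\Cl$ be its Clifford algebra, without the grading. It is an Azumaya algebra on $Y$.

Let $Y^\circ\subset Y$ be the locus with a single summand. There the automorphism group is $\mu_2$. A splitting into ranks $2a$ and $2b$ has codimension $4ab(2g-2)\geq 2$. The center $\mu_2$ splits every sheaf on $Y$ into an even and an odd part; $\CE$ and $\CH$ are odd.

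\subsection{The theta sheaf}\label{s:theta}
Let $W$ be a family of $\omega$-symplectic bundles over a base $S$. For a locally free subsheaf $W_1\subset W$, make $W_1\times\omega$ a group by
\[
(w,z)(w',z')=(w+w',\,z+z'+\tfrac12\la w,w'\ra).
\]
Push out the stack of its torsors along $\Bun_\omega\to\BA^1$. We get an $\BA^1$-torsor $J(W_1)\to\Bun_{W_1}$. Let $D^\psi(J(W_1))$ be the category of objects equivariant against $e^z$. If $W_1$ is isotropic, then $J(W_1)=\Bun_{W_1}\times\BA^1$.

Call a Lagrangian subbundle $\CL\subset W$ \emph{negative} if $H^0(\CL)=H^0(\Sym^2\CL)=0$ on all fibers. Such pairs $(W,\CL)$ form a smooth cover of the stack of all $W$ \cite{ds}. Put $\bA=H^0(W/\CL)$, so that $\Bun_\CL=\bA^*$. The boundary map $\partial\colon\bA\to\bA^*$ is symmetric; put $q(a)=\frac12\la\partial a,a\ra$. Let $\theta_\CL$ be the direct image of $e^z[-\on{rk}\bA]$ under $J(\CL)\to J(W)$.

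\begin{lem}\label{SvN}
The functor $D(S)\to D^\psi(J(W))$, $\CN\mapsto\CN\otimes\theta_\CL$, is an equivalence. The value of $\theta_\CL$ on the trivial torsor is $\int_\bA e^q[-\on{rk}\bA]$.
\end{lem}

\begin{proof}
The map $J(\CL)=\bA^*\times\BA^1\to J(W)$ is an $\bA$-torsor. A \v Cech computation shows that $a\in\bA$ acts by $(\xi,z)\mapsto(\xi+\partial a,\,z+\la\xi,a\ra+q(a))$. After the Fourier transform in $\xi$, this is the action of $\bA$ on itself by translations, twisted by $e^q$. So the equivariant objects are the products of $e^q$ with pullbacks from $S$, and $\theta_\CL$ corresponds to $e^q$.
\end{proof}

In particular, for $S$ smooth and connected, $\theta_\CL$ is a shift of a simple holonomic module, and two such generators differ by a local system of rank one. The line $\det\RG(\CL)$ is a square root of $\det\RG(W)$. On the dense open locus $H^0(W)=0$, the Gauss integral in Lemma~\ref{SvN} is the local system of square roots of $\det q$. As an object on the gerbe it does not depend on $\CL$.

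Therefore the $\theta_\CL$ glue, uniquely subject to this normalization, to a twisted object $\vartheta(W;h)$, where $h\in J(W)$. We put $\vartheta(W)=\vartheta(W;0)$. Up to a shift this is the theta sheaf of \cite{ly1}, in its description on the stack of Lagrangian subbundles.

By Riemann--Roch,
\begin{equation}\label{RR}
\det\RG(V\otimes M)\cong\det\RG(M)^{2m+1}\otimes\det\RG(V\otimes\omega^{1/2})^{2n}.
\end{equation}
This identifies the gerbes of $V\otimes M$ and $M$. So we obtain the theta kernel
\[
\Theta_{m,n}(V,M)=\vartheta(V\otimes M)\in\CD^+_m\otimes\CD^-_n.
\]
The \emph{lift} of a cuspidal object on either factor is its pairing with $\Theta_{m,n}$. For $m=n$ we write $\Theta=\Theta_{n,n}$, and $\Psi(A)=\la A,\Theta\ra$, $\Psi'(B)=\la B,\Theta\ra$ for $A\in\CC^+$, $B\in\CC^-$. Up to a shift, $\Theta$ is the kernel $\iota^!\Theta$ of \cite{bfkt}.

\subsection{Main theorem}

\begin{thm}\label{main}
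\textup{(a)} The functors $\Psi$ and $\Psi'$ preserve cuspidality. The right adjoint $\Psi^R$ of $\Psi\colon\CC^+\to\CC^-$ is isomorphic to $\Psi'$ up to a shift.

\textup{(b)} The equivalence $\BL^+$ identifies the monad $\Psi^R\Psi$ with $\Cl\otimes-$.

\textup{(c)} There are a vector bundle $\CS$ on $Y$ with $\mathcal End(\CS)\cong\Cl$, and an equivalence $\BL^-\colon\CC^-\iso\QCoh(Y)$ compatible with all Hecke functors, such that
\[\BL^-\circ\Psi\cong\CS\otimes\BL^+.\]

\textup{(d)} The equivalence $\BL^+\otimes\BL^-$ takes the cuspidal part $(\cusp\otimes\cusp)\Theta$ of the theta kernel to a shift of $\Delta_*\CS$, where $\Delta\colon Y\to Y\times Y$ is the diagonal.
\end{thm}

The fiber of $\CS$ at $E$ is the unique simple module over $\Cl(H^1_{\on{dR}}(C,E))$, so it is the spinor module $S_E$.

\begin{cor}\label{cor}
Let $E\in Y(\BC)$. Let $A_E\in\CC^+$ and $B_E\in\CC^-$ correspond to the direct image of $\BC$ under $E\colon\on{pt}\to Y$. The category of cuspidal metaplectic Hecke eigensheaves with eigenvalue $E$ is equivalent to the category of complexes of vector spaces, with generator $B_E$. Moreover,
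\[
\Psi(A_E)\cong S_E\otimes B_E,\qquad
\Psi^R\Psi(A_E)\cong\Cl(H^1_{\on{dR}}(C,E))\otimes A_E,\qquad
\sW^-(B_E)\approx S_E^*.
\]
\end{cor}

\section{The proof}

\subsection{Two models of the theta sheaf}
We use the standard fact that there are no nontrivial local systems of rank one on the stacks $\Bun^-_k$, on the stacks of vector bundles with fixed determinant, or on the spherical orbits in the affine Grassmannian of a symplectic group.

Let $I\subset W$ be an isotropic subbundle and $W_0=I^\perp/I$. The gerbes of $W$ and $W_0$ are identified by $\det\RG(W)=\det\RG(W_0)\otimes\det\RG(I)^2$. Consider the maps $J(W)\xleftarrow{a}J(I^\perp)\xrightarrow{b}J(W_0)$.

\begin{lem}\label{reduction}
We have $\vartheta(W;-)\approx\CN\otimes a_*b^!\vartheta(W_0;-)$, where $\CN$ is a local system of rank one depending only on $\det I$.
\end{lem}

\begin{proof}
We work over the stack $S$ of all pairs $I\subset W$. The fiber square of $a$ classifies a point of $J(I^\perp)$ and a section $s$ of $W/I^\perp$. The stack $\Bun_I$ acts on it. A torsor $h\in\Bun_I$ fixes one of the two images in $J(W_0)$, and shifts the other by the central element $\pm\la s,h\ra$. By (O) only $s=0$ contributes to $b_*a^!a_*b^!$. So this functor is a shift of the identity.

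By Lemma~\ref{SvN}, the $D(S)$-linear functor $a_*b^!$ is then locally the tensor product with an invertible object of $D(S)$, that is, with a shifted local system of rank one. This local system comes from the Levi quotient, by contraction. Hence it comes from $\det I$.
\end{proof}

Here is the explicit form. Let $W$ be the twist of $I\oplus W_0\oplus W/I^\perp$ by a torsor $\tau$ under a group $U$ of symplectic automorphisms acting trivially on the graded pieces. Let $h$ be induced from an $I$-torsor. Then
\begin{equation}\label{mixed}
\vartheta(W;h)\approx\CN\otimes\int_{s\in H^0(W/I^\perp)}e^{\pm\la s,h\ra}\,\vartheta(W_0;\rho_s(\tau)),
\end{equation}
where $\rho_s\colon U\to W_0\times\omega$ is the homomorphism $u\mapsto(us-s,-\frac12\la s,us\ra)$.

Next let $W'$ be a modification of $W$ at $x$ such that $\Lambda=W'/(W\cap W')$ is annihilated by the maximal ideal of $x$ and has dimension $r$. The gerbes are identified by $\det\RG(W')=\det\RG(W)\otimes(\det\Lambda)^2$. Consider $J(W)\xleftarrow{a}J(W\cap W')\xrightarrow{a'}J(W')$. For $w\in\Lambda$ with a lift $\tilde w$ to $W'$, let $h_w\in J(W)$ be the torsor glued at $x$ by $(\tilde w,0)$.

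\begin{lem}\label{lattice}
There is an isomorphism $u\colon\vartheta(W';-)\cong a'_*a^!\vartheta(W;-)[-r]$ over the stack of all $(W,W',x)$. In particular, $\vartheta(W')\cong\int_{w\in\Lambda}\vartheta(W;h_w)[-r]$.
\end{lem}

\begin{proof}
Locally choose a negative $\CL\subset W$ which surjects onto $W/(W\cap W')$. Then $\CL'=\CL\cap W'$ is a negative Lagrangian subbundle of $W'$, and $J(\CL)\times_{J(W)}J(W\cap W')=J(\CL')$. By base change, $a'_*a^!\theta_\CL[-r]=\theta_{\CL'}$.

So the two sides differ by a local system of rank one, which must come from $C$. It is trivial because $\CL$ can be chosen globally over $C$: take for $\CL$ a sum of very negative line bundles, put $W=\CL\oplus(\CL^*\otimes\omega)$, and twist $r$ of the line bundles by $\CO(-x)$.
\end{proof}

\begin{lem}\label{square}
For two modifications at distinct points, the two compositions of the isomorphisms $u$ agree up to a nonzero scalar. The scalar is $1$ if both modifications have the same even $r$.
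\end{lem}

\begin{proof}
The objects are simple and the base is connected, which gives the first claim. The pullback of $\vartheta(W_1\oplus W_2;-)$ to $J(W_1)\times J(W_2)$ is the external product, as one sees from the $\theta_\CL$. For a modification of $W_1$ alone, $u$ is a fixed multiple of $u\boxtimes1$, and likewise for $W_2$. So the scalar does not change when we add a summand to $W$, and we may compute it for modifications in different summands. There the fixed multiples cancel. What remains comes from interchanging two shifts by $r$ and two determinant lines of degree $r$, and is $1$ for even $r$.
\end{proof}

\subsection{The Hecke functors on the theta kernel}
The following is a global version, in all ranks, of the computation in \cite[Lemma 3.1.1]{bfkt}.

\begin{prop}\label{hecke}
There is an isomorphism $\alpha\colon\sH^+\Theta\cong\sH^-\Theta$. The objects $\Theta_{m,n}\boxtimes\one_C[\pm1]$ are direct summands of $\sH^+\Theta_{m,n}$ if $m>n$, and of $\sH^-\Theta_{m,n}$ if $m<n$.
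\end{prop}

\begin{proof}
Apply Lemma~\ref{lattice} to $W=V\otimes M$. A minimal modification of $V$ has $\Lambda=\lambda\otimes M_x$, and a minimal modification of $M$ has $\Lambda=V_x\otimes\lambda$. The square root provided by \eqref{RR} changes by $\lambda^{2n}\otimes\omega_x^n$ in the first case and by $\lambda^{2m+1}$ in the second. This is $\det\Lambda$ in both cases, so the identifications of gerbes agree with those defining $\sH^\pm$.

Let $\mathfrak C\subset W(x)/W$ be the cone of tensors $v\otimes\mu$ with $(v,v)=0$. Trivialize $V$ and $M$ on the formal disc, with coordinate $t$. For $w\in\mathfrak C$ let $h_w$ be glued by $(t^{-1}v\otimes\mu,0)$. This is the torsor of Lemma~\ref{lattice} for a modification of $V$, so it does not depend on the trivializations. Hence $\sH^+\Theta_{m,n}$ is the integral of $\vartheta(W;h_w)$, shifted by $-d$ with $d=2m+2n-1$, over
\[
X^+=\{(\ell,w):\ \ell\in Q,\ w\in\ell\otimes M_x\}\longrightarrow\mathfrak C.
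\]

A minimal modification of $M$ is generated over $M\cap M'$ by $t^{-1}\mu+c\mu'$, where $\la\mu,\mu'\ra=1$ and $c\in\BA^1$. The corresponding torsor differs from the one glued by $(t^{-1}v\otimes\mu,0)$ by the central element $\pm c(v,v)/2$. Integration over $c$ imposes $(v,v)=0$. Hence $\sH^-\Theta_{m,n}$ is the same integral over
\[
X^-=\{(\ell,w):\ \ell\in\BP(M_x),\ w=v\otimes\mu,\ \mu\in\ell,\ (v,v)=0\}\longrightarrow\mathfrak C.
\]

Both $X^\pm$ are rationally smooth of dimension $d$. Both maps are proper, and are isomorphisms away from the vertex. The fibers over the vertex are $Q$ and $\BP^{2n-1}$. We apply the decomposition theorem, equivariantly for the structure group of $\mathfrak C$. If $m=n$, both maps are small, and both direct images are $\IC(\mathfrak C)$. If $m>n$, then $H^{d+1}(Q)\neq0$, so the direct image from $X^+$ has the summands $\delta_0[\pm1]$. If $m<n$, the same holds for $X^-$.
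\end{proof}

In particular, $\Psi$ and $\Psi'$ intertwine $\sH^+$ and $\sH^-$.

\subsection{Integration over a unipotent radical}\label{s:unip}
Let $(X,Z)$ stand for either $(V,M)$ or $(M,V)$. Fix an isotropic subbundle $F\subset X$ and put $X'=F^\perp/F$. Put $F^\natural=(X/F^\perp)^*$; this is $F$ if $X=V$, and $F\otimes\omega^{-1}$ if $X=M$. Let $U$ be the unipotent radical of the stabilizer of $F$ in the split bundle $F\oplus X'\oplus X/F^\perp$, and let $X_\tau$ be the twist of the split bundle by a $U$-torsor $\tau$. The group $U$ is a central extension of $F^\natural\otimes X'$ by $U_0$, where $U_0=\Lambda^2F$ or $U_0=\Sym^2F\otimes\omega^{-1}$.

Apply \eqref{mixed} with $I=F\otimes Z$. Then $s$ is a map $F^\natural\to Z$, and the formula for $\rho_s$ shows two things.
\begin{itemize}
\item[(i)] On $U_0$, the map $\rho_s$ is central. Up to a nonzero constant it is the pullback by $s$ of the form of $Z$, viewed in $\Hom(U_0,\omega)$.
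\item[(ii)] If $s$ has isotropic image, then $\rho_s$ is the composition $U\to F^\natural\otimes X'\xrightarrow{s}Z\otimes X'$.
\end{itemize}

Comparing square roots of determinants in what follows may introduce local systems of order two. They are constant along the unipotent fibers over which we integrate, and they preserve cuspidality. We mention them only where they are visible.

\begin{lem}\label{step}
Let $\beta\in\Hom(F^\natural\otimes X',\omega)$, and let $h$ be an $F\otimes Z$-torsor. Then
\[\int_\tau e^{-\la\beta,\tau\ra}\,\vartheta(X_\tau\otimes Z;h)\]
is an integral over the maps $s\colon F^\natural\to Z$ with isotropic image. Stratify these maps by the rank and degree of the saturation $N$ of the image. Put $Z'=N^\perp/N$, and let $\tau_Z$ be the unipotent torsor describing $Z$ relative to $N$. The contribution of a stratum is the integral of
\[e^{\pm\la s,h\ra}\,\vartheta(X'\otimes Z';\rho_{s'}(\tau_Z))\]
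over the pairs $(s,s')$ with $s'\in\Hom(N\otimes X',\omega)$ and $\pm s'\circ s=\beta$. This holds up to a shift and a local system of rank one depending only on $F$ and $N$.
\end{lem}

\begin{proof}
By (i) and (O), integration over $\Bun_{U_0}$ forces $s$ to be isotropic. By (ii), $\rho_s(\tau)$ is then induced from an $N\otimes X'$-torsor. Apply \eqref{mixed} again, with $I=N\otimes X'$. Now $\tau$ enters only through $e^{\la\pm s'\circ s-\beta,\tau\ra}$, and (O) finishes the proof.
\end{proof}

\subsection{Cuspidal objects first occur in equal rank}\label{s:tower}

\begin{lem}\label{antitemp}
Let $X\in\CD^\pm$ be bounded above on $\CU$. Suppose that $X[-1]$ is a direct summand of $\sH_xX$. Then $\la B,X\ra=0$ for every cuspidal $B$.
\end{lem}

\begin{proof}
Put $X_k=j^*\sH_x^kj_*j^*X$. We claim that $X_k\in D^{\leq c}(\CU)$ with $c$ independent of $k$. Indeed, $\sH_x^k$ is the convolution with a perverse sheaf, and its twisted product with $j^*X$ is bounded above uniformly in $k$. The map from the support of this product to $\CU\times\CU$ is affine, since its fibers consist of isomorphisms of two bundles with poles of bounded order at $x$. So the direct image to $\CU\times\CU$ is right exact. The renormalized direct image along $\CU\times\CU\to\CU$ is right exact up to a fixed shift \cite{dg1}. This proves the claim.

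The split inclusion $X\to\sH^k_xX[k]$ gives a map $u_k\colon j^*X\to X_k[k]$. Since $\sH_x^kB$ is cuspidal, Lemma~\ref{basic}(a) gives
\[\la B,\sH_x^kX\ra=\la\sH_x^kB,X\ra=\la\sH_x^kB,j_*j^*X\ra=\la B,X_k\ra.\]
Hence $\la B,u_k\ra$ is a split injection.

Write $j^*X$ as a filtered colimit of compact objects $\CF_i$. A compact object of $D(\CU)$ has no nonzero maps to $D^{\leq c-k}(\CU)$ for $k\gg0$ \cite{dg1}. So the composition of $\CF_i\to j^*X$ with $u_k$ vanishes for large $k$. Therefore every map $\la B,\CF_i\ra\to\la B,X\ra$ is zero on cohomology. Passing to the colimit gives $\la B,X\ra=0$.
\end{proof}

\begin{prop}\label{tower}
The functors $\Psi$ and $\Psi'$ preserve cuspidality, and $\Psi'$ is conservative.
\end{prop}

\begin{proof}
By Proposition~\ref{hecke} and Lemma~\ref{antitemp}, applied fiberwise, every lift of a cuspidal object to a group of smaller rank is zero.

To compute a constant term of a lift, apply Lemma~\ref{step} with $\beta=0$ and $h=0$. As $s$ is generically surjective onto $N$, we get $s'=0$. So the integrand is $\vartheta(X'\otimes Z')$, which does not depend on $\tau_Z$. If $N\neq0$, the integral over $\tau_Z$ against a cuspidal object vanishes. Only $s=0$ remains. Thus the constant term along $F$ of the lift to $X$ is the lift to $X'$, up to a shift and a local system of rank one. This proves the first claim. It also shows that the first nonzero lift of a cuspidal object is cuspidal.

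Let $0\neq B\in\CC^-$. We show that its lift to $\Bun^+_{2n}$ is nonzero. Choose a geometric point $M_0$ with $B(M_0)\neq0$. Take $F=M_0$ and $X'=\CO$, and let $\tau$ run over $\Bun_{U_0}$. Integrate the lift against the character given by the form of $M_0$. By (i) and (O), this forces $s\colon M_0\to M$ to be an isometry. The result is $B(M_0)\otimes\vartheta(M_0)$, up to a shift. It is nonzero, since a Gauss integral is one-dimensional.

Suppose now that $\Psi'B=0$. Then the first nonzero lift $A$ of $B$ lies in $\CC^+_m$ for some $m>n$. By Proposition~\ref{hecke}, $A\boxtimes\one_C[1]$ is a summand of $\sH^+A$. Apply Theorem~\ref{GLC} in rank $m$, and take a nonzero fiber of $\BL^+A$. We find an irreducible $\Sp(2m)$-local system with a trivial summand of rank one, which is impossible.
\end{proof}

\subsection{Whittaker coefficients}\label{s:whit}

\begin{prop}\label{whit}
\textup{(a)} We have $(\sW^+\otimes1)\Theta\approx\Poinc^-$. Hence $\sW^+\circ\Psi'\approx\sW^-$ on $\CC^-$.

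\textup{(b)} There is a direct sum $\CV$ of shifted vector bundles on $Y$, of total rank $2^{2\nu}$, such that $\sW^-(\Psi A)\cong\Gamma(Y,\CV\otimes\BL^+A)$ for $A\in\CC^+$.
\end{prop}

\begin{proof}
(a) Let $V_k$ be the reduction of $V$ by the $k$-th term of its flag. Then $V_{k-1}$ is obtained from $V_k$ by a torsor under the group $U$ attached to the line $F=\omega^{n+1-k}$. The $k$-th summand of $\chi$ is the character given by the next line $F_1=\omega^{n-k}\subset V_k$. We integrate over these torsors in the order $k=1,\ldots,n$, using Lemma~\ref{step} with $Z=M_{k-1}$, where $M_0=M$.

Since $F_1$ is a subbundle, the equation on $(s,s')$ forces $s$ to be an isomorphism onto a line subbundle $N\subset M_{k-1}$. It also forces $s'$ to be, up to a sign, the inclusion of $N^\natural=F_1$ in $V_k$. Put $M_k=N^\perp/N$.

For $k<n$ the line $F_1$ is isotropic. By (ii), $\rho_{s'}(\tau_Z)$ is induced from an $F_1\otimes M_k$-torsor $h$. This $h$ is the twist in the next step, where $\pm\la s,h\ra$ is the extension class between two consecutive lines of the flag of $M$. For $k=n$ we have $M_n=0$, and $s'$ is a unit vector in $V_n=\CO$. By (i), $\rho_{s'}(\tau_Z)$ is a nonzero multiple of the last extension class of $M$. All the local systems $\CN$ are constant, since the determinants involved are fixed. Altogether we obtain the direct image of $e^\chi$ from $\fW^-$.

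(b) We run the same induction with $V$ and $M$ exchanged. The first $n-1$ steps produce an isotropic flag in $V$ with quotients $\omega^{n-1},\ldots,\omega$. In the last step $U=U_0=\omega$, and its character is nontrivial. By (i) this produces a unit vector in the remaining bundle of rank three, after a rescaling. Its orthogonal complement is $L\oplus L^{-1}$ for a line bundle $L$.

For $0\leq k\leq n-1$, let $\fB_k$ be the stack of bundles $V$ with an isotropic flag with quotients
\[\omega^{n-1},\ldots,\omega^{k+1},\ L,\ \omega^k,\ldots,\omega,\]
followed by $\omega^0=\CO$, together with a splitting of the extension of $\omega^k$ by $L$. Here $L$ varies. Let $\chi_k$ be the sum of the extension classes of $\omega^{i-1}$ by $\omega^i$ for $1\leq i\leq n-1$; the class with $i=k+1$ is defined by means of the splitting. We have shown that $\sW^-(\Psi A)$ is the integral over $\fB_0$ of $A\otimes e^{\chi_0}\otimes\CN(L)$, where $\CN$ is a local system of order at most two on the Picard stack. Here and below we allow shifts depending on $\deg L$.

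For $k<n-1$, the integrals over $\fB_k$ and $\fB_{k+1}$ agree. Indeed, let $R$ be the subquotient with pieces $\omega^{k+1}$ and $L$, and let $\xi$ be the extension of $\omega^k$ by $R$. The splitting is a reduction of $\xi$ to $\mathcal Hom(\omega^k,\omega^{k+1})$. By (P), we may replace the integral over these reductions by the integral of $e^{\la\pi,\xi\ra}$ over the retractions $\pi\colon R\to\omega^{k+1}$. Placing $\ker\pi\cong L$ before $\omega^{k+1}$ in the flag gives exactly $(\fB_{k+1},\chi_{k+1})$.

On $\fB_{n-1}$ the line $L$ comes first. By (P) with $\CG_1=0$, we may replace the splitting by an integral over all $\pi\colon L\to\omega^n$. The locus $\pi=0$ contributes an integral of a constant term of $A$, which is zero. A nonzero $\pi$ identifies $L$ with $\omega^n(-D)$ for some $D\in C^{(d)}$. Its contribution is the Whittaker coefficient $\sW_D(A)$ attached to the divisor $D$ times the first fundamental coweight.

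By the geometric Casselman--Shalika formula \cite{fgv},
\begin{equation}\label{CS}
(D\mapsto\sW_D(A))\approx\Gamma(Y,\CE^{(d)}\otimes\BL^+A)\quad\text{on }C^{(d)}.
\end{equation}
Here $\CE^{(d)}$ is the sheaf of $S_d$-invariants in the direct image of $\CE^{\boxtimes d}$. To get this form of the formula, apply the Hecke functor of $\St^{\boxtimes d}$ to the basic Whittaker sheaf, push forward to $C^{(d)}$, and take $S_d$-invariants. By \cite{fgv}, the fiber at $\sum d_ix_i$ is the clean Whittaker sheaf attached to the irreducible representations $\Sym^{d_i}\St$. So the whole family is the $*$-extension from the stratum of highest weight. Over that stratum the convolution map is an isomorphism, and the family is the exponential sheaf. This gives \eqref{CS}.

Let $\eta$ be the local system on $C$ corresponding to $\CN$. Then
\[\RG_{\on{dR}}(C^{(d)},(\CE\otimes\eta)^{(d)})=\Lambda^dH^1_{\on{dR}}(C,\CE\otimes\eta)[-d],\]
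and $H^1_{\on{dR}}(C,\CE\otimes\eta)$ is a vector bundle of rank $2\nu$ on $Y$. Summing over $d$ proves (b).
\end{proof}

\subsection{The adjoint functor}

\begin{lem}\label{poinc}
For $B\in\CC^\pm$ we have $\Hom(\Poinc^\pm,B)\approx\sW^\pm(B)$.
\end{lem}

\begin{proof}
Let $T$ be the maximal torus. The map $f$ factors through $i\colon\fW^\pm/T\to\CU$. This is a closed embedding, because $\fW^\pm/T$ is closed in the stratum of type $(2g-2)\rho^\vee$. The gerbe is trivial on $\fW^\pm/T$. By Lemma~\ref{basic}(a), we may compute the left hand side on $\fW^\pm/T$, with $i^!B$ in place of $B$.

The $n$ summands of $\chi$ give a smooth map $\fW^\pm/T\to\BA^n/T$ with unipotent fibers. Let $\Xi$ be the Fourier transform of the direct image of $i^!B$. By adjunction, the left hand side is $\Hom(o_*\one,\Xi)$ up to a shift, where $o\colon\on{pt}\to\BA^n/T$ is a point of the open orbit.

The $!$-restriction of $\Xi$ to a coordinate hyperplane is computed from a constant term of $B$, so it vanishes. Thus $\Xi$ is a $*$-extension from the open orbit. As $o$ is finite \'etale over that orbit, $\Hom(o_*\one,\Xi)\approx o^!\Xi\approx\sW^\pm(B)$.
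\end{proof}

So a shift $\CP^\pm$ of $\cusp(\Poinc^\pm)$ corepresents $\sW^\pm$ on $\CC^\pm$, and it is compact there. We normalize $\BL^+$ by $\BL^+\CP^+=\CO_Y$.

\begin{lem}\label{support}
Let $\CD$ be a compactly generated $\QCoh(\LS)$-module category. Let $K\in\CD\otimes\QCoh(Y)$, and suppose that the tensor products of $K$ with $\CE$ in the first and in the second variable are isomorphic. Then $K$ belongs to the localization to $Y$ in the first variable. If $\CD=\QCoh(Y)$, then $K$ is set-theoretically supported on the image of $\Delta$.
\end{lem}

\begin{proof}
Let $(E,E')$ be a geometric point of $\LS\times Y$ such that the tensor product of $K$ with its skyscraper is nonzero. Taking $\Hom$ from a compact object, we find a nonzero complex of vector spaces $\Xi$ with $\Xi\otimes E\cong\Xi\otimes E'$. Now $E'$ is semisimple and multiplicity free, and has the same rank as $E$. Hence $E\cong E'$ as local systems, and therefore as symplectic local systems. Both claims follow, since skyscrapers generate the sheaves supported on a given closed subset, as well as the sheaves on a given open substack.
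\end{proof}

\begin{prop}\label{adjoint}
The object $\CK=(1\otimes\cusp)\Theta$ lies in $\CC^+\otimes\CC^-$, and $\Psi\CP^+\approx\CP^-$. The right adjoint $\Psi^R$ is continuous and conservative.
\end{prop}

\begin{proof}
The category $\CD^+$ is compactly generated \cite{dg2}. The pairing $\CD^+\otimes\CC^+\to\on{Vect}$ is an object of $(\CD^+)^\vee\otimes\QCoh(Y)$ to which Lemma~\ref{support} applies. So $\la A,X\ra=\la A,\cusp X\ra$ for $A\in\CC^+$. In particular,
\begin{equation}\label{pairing}
\la\CP^+,A\ra\approx\la A,\Poinc^+\ra=\sW^+(A).
\end{equation}

Lemma~\ref{support} also applies to $(1\otimes\Psi')\CK\in\CD^+\otimes\CC^+$, by Proposition~\ref{hecke}. The functor $1\otimes\Psi'$ is conservative by Proposition~\ref{tower}. So $\CK$ is cuspidal in the first variable as well. Since $\Psi A$ is cuspidal, $\Psi A=\la A,\CK\ra$. By \eqref{pairing} and Proposition~\ref{whit}(a),
\[\Psi\CP^+\approx(\sW^+\otimes1)\CK\approx\cusp(\Poinc^-)\approx\CP^-.\]

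Thus $\Psi$ takes the compact generators of Theorem~\ref{GLC} to Hecke translates of $\CP^-$, which are compact. So $\Psi^R$ is continuous. If $\Psi^RB=0$, then $\sW^-$ kills all Hecke translates of $B$. Then $\sW^+$ kills all Hecke translates of $\Psi'B$. Hence $\Psi'B=0$, and $B=0$.
\end{proof}

From now on we identify $\CC^+$ with $\QCoh(Y)$. Write the monad $\sT=\Psi^R\Psi$ as $\sT(\CF)=p_{2*}(K\otimes p_1^*\CF)$, with $K\in\QCoh(Y\times Y)$. By the \emph{fiber} of a kernel at $y$ we mean its pullback to $\{y\}\times Y$. Lengths are measured on an \'etale chart. For example, the fiber of $\Delta_*\CO$ at $y\in Y^\circ$ has length $2$.

\begin{lem}\label{flat}
The cohomology sheaves $K^i$ are supported on the image of $\Delta$, and are finite and flat over the first factor. The fiber of $\bigoplus_iK^i$ at $y\in Y^\circ$ has length $2^{2\nu+1}$.
\end{lem}

\begin{proof}
By adjunction, $\Psi^R$ intertwines the Hecke functors. So $\alpha$ gives $p_1^*\CE\otimes K\cong p_2^*\CE\otimes K$, and Lemma~\ref{support} gives the statement on the support. We have
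\[\Gamma(Y,\sT\CF)=\Hom(\Psi\CP^+,\Psi\CF)\approx\sW^-(\Psi\CF)\cong\Gamma(Y,\CV\otimes\CF).\]
Therefore $p_{1*}K\approx\CV$, and
\begin{equation}\label{push}
p_{1*}(K\otimes p_2^*\CE_x^{\otimes k})\approx\CV\otimes\CE_x^{\otimes k}\qquad(k\geq0).
\end{equation}

\'Etale locally on its coarse space, $Y$ is the quotient of an affine scheme by a finite group $\Gamma$, and $\CE_x$ comes from a faithful representation of $\Gamma$. So each isotypic component of $K^i$ for the second copy of $\Gamma$ is a sum of direct summands of cohomology sheaves of \eqref{push}. These are vector bundles, which proves finiteness and flatness. Over $Y^\circ$ we have $\Gamma=\mu_2$. The cases $k=0$ and $k=1$ show that the even and the odd component each have rank $2^{2\nu}$.
\end{proof}

By flatness, $\bigoplus_iK^i$ is a graded algebra for convolution, in the abelian category of sheaves on $Y\times Y$.

\subsection{The Clifford relations}\label{s:cliff}
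Let $V'$ be a minimal modification of $V$, and put $W=V\otimes M$, $W'=V'\otimes M$. By Lemma~\ref{lattice}, the embedding $\{0\}\subset\Lambda=\lambda\otimes M_x$ gives a map $\gamma\colon\vartheta(W)\to\vartheta(W')[2n]$. We integrate it over $Q$ and compose with the fundamental class of $Q$. The result is a morphism
\[\eps\colon\Theta\boxtimes\one_C\to\sH^+\Theta[1].\]
In terms of the proof of Proposition~\ref{hecke}, it is induced by a map $\delta_0\to\IC(\mathfrak C)[1]$. Subscripts $1,2$ below refer to the two factors of $C^2$.

\begin{lem}\label{local}
\textup{(a)} Away from the diagonal of $C^2$ we have $\eps_1\eps_2=\eps_2\eps_1$, under the geometric interchange of the two unshifted Hecke functors $\sH^+[2n-1]$. Moreover, $\alpha_1$ commutes with $\eps_2$ there up to a nonzero scalar.

\textup{(b)} On the diagonal, the composition of $\eps_1\eps_2$ with the counit $\sH^+_x\sH^+_x\to\on{Id}$ is the action of a nonzero multiple of $c_1(\omega)\in H^2(C)$.
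\end{lem}

\begin{proof}
(a) Lemma~\ref{lattice} holds for all Heisenberg torsors. So a composition of two Hecke functors at distinct points, applied to $\Theta$, is the integral of $\vartheta(W;h_{w_1}h_{w_2})$ against $\IC(\mathfrak C_1)\boxtimes\IC(\mathfrak C_2)$. The maps $\eps_i$ and $\alpha_i$ act on the $i$-th factor. This description can be reached in two orders, which agree up to a scalar by Lemma~\ref{square}.

For two modifications of $V$ we have $r=2n$, so the scalar in that lemma is $1$. The identification \eqref{RR} adds no sign. Indeed, the determinant lines being interchanged have even degree, and the normalizing constants depend only on the connected component of $V$, so they are the same for both orders. Finally, in terms of the unshifted functors both maps $\eps_i$ have even degree.

(b) The counit is given by restricting to those pairs of modifications which return to $V$, and integrating over $Q$. So we have to compute $\int_Q\gamma'\gamma$, where $\gamma'$ is attached to the inverse modification.

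Put $\phi(w)=\vartheta(W;h_w)$ on $\Lambda$, and $\phi'(w')=\vartheta(W';h_{w'})$ on $W/(W\cap W')=\Lambda^*$. By Lemma~\ref{lattice} and the Heisenberg commutation relation, $\phi'$ is the Fourier transform of $\phi$. The map $\gamma$ is obtained by integrating $\phi$ against $\delta_0\to\one_\Lambda$. Similarly, $\gamma'$ comes from $\delta_0\to\one_{\Lambda^*}$, whose Fourier transform is the restriction map $\one_\Lambda\to\delta_0[4n]$. The resulting identification of the target of $\gamma'$ with a shift of $\vartheta(W)$ is the given one up to a scalar, since both come from isomorphisms of simple objects on $J(W)$. Thus $\gamma'\gamma$ is a nonzero multiple of the Euler class $c_{2n}(\Lambda)$.

Let $\zeta$ be the hyperplane class of $Q$, and $\kappa=c_1(\omega)$. Then $c_1(\lambda)=-\zeta-\kappa$ and $c_1(M_x)=n\kappa$. The quadric has degree $2$, and $\int_Q\zeta^{2n}=0$ because $H^2(B\SO(2n+1),\BC)=0$. Therefore
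\[
\int_Qc_{2n}(\lambda\otimes M_x)=\int_Q\bigl(\zeta^{2n}+(2n\kappa-n\kappa)\,\zeta^{2n-1}\bigr)=2n\kappa.\qedhere
\]
\end{proof}

Pairing $\eps$ with $\CF$ and taking cohomology along $C$ gives $\Psi\CF\to\Psi(\CH\otimes\CF)$. By adjunction and the self-duality of $\CH$, this is a map $\Delta_*\CH\to K$. We write $a\mapsto\eps_a$ for the induced map to $K^0$.

\begin{prop}\label{relation}
After rescaling $\eps$ we have $\eps_a\eps_b+\eps_b\eps_a=2(a,b)$. Thus $\eps$ extends to an algebra homomorphism $\varphi\colon\Delta_*\Cl\to K^0$.
\end{prop}

\begin{proof}
By flatness it suffices to work over $Y^\circ$. The geometric interchange of the unshifted Hecke functors acts as the ordinary flip of $\CE\boxtimes\CE$. This is the sign rule in the Satake equivalence, under which the flip of $H^*(Q)\otimes H^*(Q)$ is the ordinary one. On $H^2_{\on{dR}}(C^2,\CE\boxtimes\CE)=\CH\otimes\CH$, the ordinary flip acts by $a\otimes b\mapsto-b\otimes a$. Therefore $\eps_1\eps_2-\eps_2\eps_1$ is the \emph{anti}commutator, viewed as a section of $K^0\otimes\CH\otimes\CH$.

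By Lemma~\ref{local}(a) this class vanishes off the diagonal. So it comes from cohomology with supports on the diagonal, through the Gysin map
\[\RG_{\on{dR}}(C,\CE\otimes\CE)\to\CH\otimes\CH.\]
Over $Y^\circ$ the source has locally free cohomology, so locally this map factors through its $H^0$. That sheaf is spanned by the symplectic form, whose image is the tensor dual to the form on $\CH$. Hence $\eps_a\eps_b+\eps_b\eps_a=2(a,b)z$ for some $z\colon\Delta_*\CO\to K^0$.

For a local orthonormal basis $a_i$ of $\CH$ we get $\sum_i\eps_{a_i}^2=2\nu z$. On the other hand, this sum is obtained by restricting $\eps_1\eps_2$ to the diagonal, contracting with the symplectic form, and integrating over $C$. By Lemma~\ref{local}(b) it is a nonzero multiple of $(2g-2)$ times the unit. So $z$ is a nonzero scalar.
\end{proof}

The map $H^1_{\on{dR}}(C,\CE)\to H^1_{\on{dR}}(C\smallsetminus x,\CE)$ is injective. So Lemma~\ref{local}(a) shows that $\alpha$ commutes with the $\eps_a$ up to a scalar. By the Clifford relation this scalar is $\pm1$. If it is $-1$, we compose $\alpha$ with the action of $-1\in\Sp(2n)$ on $\QCoh(Y)$. We may thus assume that $\alpha$ commutes with the Clifford action.

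\begin{prop}\label{monad}
We have $K=K^0$, and $\varphi$ is an isomorphism.
\end{prop}

\begin{proof}
Let $y\in Y^\circ(\BC)$, and let $S_y$ be the spinor module with its parity grading. The fiber of $\Delta_*\Cl$ at $y$ is the bimodule
\[(S_y\otimes S_y^*)\oplus(\Pi S_y\otimes S_y^*),\]
where $\Pi$ changes the parity and the second tensor factor is only a multiplicity space with the right action. The two summands are simple and not isomorphic. The kernel of $\varphi_y$ is a sub-bimodule. Since $\alpha_x$ is compatible with $\varphi$ and $\CE_x$ is odd, this kernel is isomorphic to its own parity change. So it is either zero or everything.

In the second case the unit vanishes on the fiber at $y$. The identity of $K^i$ factors through the unit, so all fibers of the $K^i$ at $y$ would vanish. This contradicts Lemma~\ref{flat}. Hence $\varphi_y$ is injective.

The source of $\varphi_y$ has length $2^{2\nu+1}$. By Lemma~\ref{flat}, $K^i=0$ for $i\neq0$, and $\varphi$ is an isomorphism over $Y^\circ$. Locally $\varphi$ is a map between vector bundles of equal rank on the first factor. Since $Y\smallsetminus Y^\circ$ has codimension at least $2$, it is an isomorphism everywhere.
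\end{proof}

All convolution powers of $K$ lie in cohomological degree zero. So $\varphi$ identifies the monads, which proves Theorem~\ref{main}(b). By Proposition~\ref{adjoint} and the Barr--Beck--Lurie theorem, $\Psi^R$ identifies $\CC^-$ with the category of $\Cl$-modules in $\QCoh(Y)$, and $\Psi$ with the free module functor.

\subsection{The spinor bundle and the equivalence}
Let $Y'\subset Y$ be the open substack where the vector bundle underlying $\CE$ has no sections. It contains the irreducible unitary local systems, so it is dense. Over $Y'$, the space $H^0(C,\CE\otimes\omega)$ is a Lagrangian subbundle of $\CH$. Induce the trivial module from its exterior algebra to $\Cl$, extend the result to a coherent $\Cl$-module on $Y$, and let $\CS$ be the double dual.

\'Etale locally $\Cl=\mathcal End(\CS_0)$ for a vector bundle $\CS_0$. Then $\CS$ is the tensor product of $\CS_0$ with a reflexive sheaf of rank one, which is invertible because $Y$ is smooth. So $\CS$ is a vector bundle and $\mathcal End(\CS)=\Cl$. We make $\CS$ a right module by the standard anti-involution, and put
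\[\BL^-(B)=\CS\otimes_{\Cl}\Psi^R(B).\]
This is an equivalence, and $\BL^-\Psi(\CF)=\CS\otimes\CF$.

\begin{lem}\label{allhecke}
The equivalence $\BL^-$ is compatible with all Hecke functors.
\end{lem}

\begin{proof}
Transport the Hecke functors of $\CC^-$ to $\QCoh(Y)$. The kernel $K_\sH$ of $\sH^-$ satisfies $K_\sH\otimes p_1^*\CS\cong\Delta_*(\CS\otimes\CE)$ by $\alpha$, compatibly with the Clifford action. Morita equivalence gives $\alpha_0\colon K_\sH\cong\Delta_*\CE$.

Iterating $\alpha_0$, we identify the kernel of any external product of tensor powers of $\St$ with the expected one, compatibly with restriction to diagonals. These kernels have no negative $\on{Ext}$'s, so no higher coherences arise. Every irreducible representation is a summand of such a product. By the first fundamental theorem of invariant theory, the morphisms between these products are generated by the transpositions, the symplectic form and its dual. So it remains to check the transposition and the form.

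By flatness we may do this over $Y^\circ$. There Schur's lemma applies, separately on the even and the odd part of $\QCoh(Y^\circ)$. The transposition acts as $c_\pm$ times the flip of $\CE\boxtimes\CE$, with $c_\pm^2=1$. Since $\CE$ is odd, the braid relation gives $c_+=c_-$. The relation $\Lambda^{2n+1}\St=0$ then gives $c_\pm=1$.

The form acts as $f_\pm$ times the form of $\CE$, where $f_\pm$ are invertible functions on $Y^\circ$, hence on $Y$. Moving a third factor past the form gives $f_+=f_-$. Rescale $\alpha_0$ by this function, or its inverse, on the even part only. This removes the factor and does not affect the transposition.
\end{proof}

This proves Theorem~\ref{main}(c). The Hecke functors are self-adjoint, so the pairings on $\CC^+$ and $\CC^-$ are balanced over $\QCoh(Y)$. By \eqref{pairing}, the pairing on $\CC^+$ is then $\Gamma(Y,-\otimes-)$ up to a shift. Since $\Psi A=\la A,\CK\ra$, the object $\CK=(\cusp\otimes\cusp)\Theta$ corresponds to a shift of the kernel of $\CS\otimes-$. That kernel is $\Delta_*\CS$, which proves (d).

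For $\CF\in\QCoh(Y)$ and $B\in\CC^-$ we have
\begin{multline*}
\Gamma(Y,\CF\otimes\Psi'B)\approx\la\Psi(\CF\otimes\CP^+),B\ra
=\la\CP^+,\Psi'(\CF\otimes B)\ra\\
\approx\sW^-(\CF\otimes B)\approx\Hom(\Psi\CP^+,\CF\otimes B)=\Gamma(Y,\CF\otimes\Psi^RB).
\end{multline*}
Hence $\Psi'\approx\Psi^R$. Together with Proposition~\ref{tower}, this proves (a).

Finally, $\sW^-(B)\approx\Hom(\Psi\CP^+,B)=\Gamma(Y,\CS^*\otimes\BL^-B)$. Corollary~\ref{cor} follows by applying this formula and Theorem~\ref{main} to the skyscraper at $E$.

\end{document}
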